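\documentclass[12pt]{amsart}
\usepackage[OT2,T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[a4paper,margin=2.5cm]{geometry}
\usepackage{hyperref}
\DeclareSymbolFont{cyrletters}{OT2}{wncyr}{m}{n}
\DeclareMathSymbol{\Sha}{\mathalpha}{cyrletters}{"58}

\newtheorem{prop}{Proposition}[section]
\newtheorem{thrm}[prop]{Theorem}
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{theorem}{Theorem}
\renewcommand*{\thetheorem}{\Alph{theorem}}
\newtheorem*{definition}{Definition}
\theoremstyle{definition}
\newtheorem{rmk}[prop]{Remark}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\TT}{\mathsf T}
\newcommand{\LL}{\mathcal L}
\newcommand{\so}{\mathfrak{so}}
\newcommand{\db}{\overline\partial}
\newcommand{\bs}{\overline\sigma}
\DeclareMathOperator{\Hom}{Hom}
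\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Rad}{Rad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\gr}{gr}
\newcommand{\step}[1]{\par\smallskip\textbf{Step #1.}}

\begin{document}

\title{Hyperk\"ahler manifolds with non-zero third cohomology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a compact hyperk\"ahler manifold of any dimension with $b_2\ge 7$ and $b_3\neq0$ is deformation equivalent to a generalized Kummer variety. Classes in $H^3$ satisfy a quadratic relation. On a Lagrangian fibration this relation produces an abelian surface, and a Shafarevich--Tate twist of the fibration is birational to a Kummer-type moduli space of sheaves on that surface. Consequently, for $b_2\ge7$, twists that lower the second Betti number, such as the Bogomolov--Guan manifolds, arise only from the Kummer type.
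\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

By a \emph{hyperk\"ahler manifold} we mean a simply connected compact K\"ahler manifold $X$ whose holomorphic $2$-forms are the multiples of a symplectic form $\sigma$. We write $\dim X=2n$. The known deformation types in dimension at least four have $b_2=7$, $8$, $23$ or $24$. Only one series among them has odd cohomology.

\begin{definition}
The manifold $X$ is \emph{of Kummer type} if it is deformation equivalent to a fiber of the sum map $A^{[n+1]}\to A$, where $A$ is an abelian surface and $n\ge2$.
\end{definition}

Such manifolds have $b_2=7$ and $b_3=8$.

The group $H^3(X,\Q)$ plays a special role in the theory of Abasheva and Rogov \cite{AR}. They attach to a Lagrangian fibration $\pi\colon X\to\PP^n$ its Shafarevich--Tate group $\Sha$. An element $s\in\Sha$ reglues $\pi$ to a new fibration $X^s$, and the identity component $\Sha^0$ yields deformations of $X$. If the fibers are reduced and irreducible, then $(\Sha/\Sha^0)\otimes\Q$ embeds into $H^3(X,\Q)$. For this reason their existence theorem for sections assumes $b_3=0$. We determine when this assumption fails.

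\begin{theorem}[Subsection \ref{end}]\label{A}
A hyperk\"ahler manifold with $b_2\ge7$ and $b_3\ne0$ is of Kummer type.
\end{theorem}

Nothing is assumed about the dimension, the Fujiki constant, or the lattice $H^2(X,\Z)$. We do not treat $b_2\le6$, where no hyperk\"ahler manifold is known.

In dimension four Guan's bounds \cite{Guan} show that the hypotheses force $(b_2,b_3)=(7,8)$. O'Grady \cite{OG} and Markman \cite{Mar2} described $H^3$ for the Kummer type. Voisin \cite{Voi} showed that for any projective $X$ with $b_3\ne0$ the intermediate Jacobian contains a Kuga--Satake factor. These results do not identify the deformation type.

The closest works are recent and concern large dimensions. Fu, Wang and Zheng \cite{FWZ} prove that $b_2\le23$ for $n\ge10$, with equality only for the $K3^{[n]}$-type. The report \cite{JS} describes, for $n>6$, how the Radon transform of a Lagrangian fibration leads to K3 and abelian surfaces, and how to recover the deformation type from them. Our argument needs no lower bound on $n$. It applies in particular in dimensions $6$ and $10$, where sporadic types exist.

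Three results from 2026 preprints are used. By the SYZ theorem \cite{EM,OA2}, a hyperk\"ahler manifold with $b_2\ge5$ deforms to one with a Lagrangian fibration. The base of such a fibration is $\PP^n$ \cite{OA1,Liu}, and there are no multiple fibers in codimension one \cite{KOS}. The first two serve only to reduce Theorem \ref{A} to the next statement. The term ``very general'' is defined in Subsection \ref{vg}.

\begin{theorem}[Theorems \ref{system}, \ref{birational}]\label{B}
Let $\pi\colon X\to\PP^n$ be a very general Lagrangian fibration with $b_2(X)\ge7$ and $b_3(X)\ne0$. Then $\PP^n$ is identified with a complete linear system $|\LL|$ on an abelian surface. For some torsion element $s\in\Sha^0$, the twist $X^s$ is birational over $|\LL|$ to the Albanese fiber of a smooth moduli space of sheaves on this surface.
\end{theorem}

The proof starts from the fact that a class $\alpha\in H^{2,1}(X)$ is a first order deformation of the cotangent bundle. We compute its obstruction: it is a product of two classes from $H^{1,1}(X)$. This relation descends to the base.

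Following \cite{FWZ}, we then consider the cohomology of the fibration over a moving line, whose variable part has finite monodromy. On the corresponding Galois cover the relation turns $\alpha$ into a Higgs field on a trivial bundle. A Bochner argument shows that this field is diagonal in a constant basis. Its eigenvalues are the $1$-forms of the abelian surface. This takes the place of the classification of root systems, which is the source of the bound $n\ge10$ in \cite{FWZ}.

Abasheva \cite{Ab} showed that a twist either preserves $b_2$ or lowers it by one. In the second case it is not bimeromorphic to a K\"ahler manifold. The Bogomolov--Guan manifolds arise in this way.

\begin{theorem}[Subsection \ref{end}]\label{C}
Let $\pi\colon X\to\PP^n$ be a Lagrangian fibration. Suppose that $b_2(X)\ge7$ and that $X$ is not of Kummer type. Then $b_2(X^s)=b_2(X)$ for all $s\in\Sha$. If the fibers are reduced and irreducible, then $\Sha/\Sha^0$ is finite. If moreover this group is trivial, some degenerate twistor deformation of $\pi$ has a holomorphic section.
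\end{theorem}

Section \ref{prelim} fixes notation and collects known facts. The quadratic relation is proved in Section \ref{quadratic} and carried to the base in Section \ref{base}. Section \ref{vanishing} shows that $H^3$ is detected by vanishing cycles. We construct the abelian surface in Section \ref{surface} and find the twist in Section \ref{twists}.

\section{Preliminaries}\label{prelim}

From now on $b_2(X)\ge7$ and $b_3(X)\neq0$. In particular $n\ge2$.

\subsection{The Lie algebra action}

Scale the Beauville--Bogomolov--Fujiki form so that $q(\sigma,\bs)=1$. By \cite{LL,Ver1} there are commuting operators $\Lambda_a$ of degree $-2$ on $H^*(X,\CC)$, linear in $a\in H^2$, such that on $H^k$
\[
[\Lambda_a,b]=(n-k/2)\,q(a,b)+R_{a,b}.
\]
The $R_{a,b}$ are derivations. They span a copy of $\so(H^2)$ and act on $H^2$ by $R_{a,b}c=q(b,c)a-q(a,c)b$. The operator $\Lambda:=\Lambda_{\bs}$ is contraction with the Poisson bivector.

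The Hodge grading lies in $\so(H^2)$, and $H^{3,0}=0$. So $H^3$ is a sum of spin representations, and the weights of $H^3\otimes H^3$ have coordinates $0,\pm1$. Hence:
\begin{equation}\label{vector}
\text{every equivariant map }H^3\otimes H^3\to\Sym^{2k+1}(H^2)^*\text{ takes values in }q^k\cdot(H^2)^*.
\end{equation}

\subsection{Very general Lagrangian fibrations}\label{vg}

Let $\pi\colon X\to B=\PP^n$ be a Lagrangian fibration with fibers $F_b$ and discriminant $\Delta$. Let $\eta$ be the pullback of the hyperplane class, and let $\mathbb V=R^1\pi_*\Q|_{B\setminus\Delta}$.

We call $\pi$ \emph{very general} if $X$ is projective of Picard rank two and $\TT:=NS(X)_\Q^\perp$ has Hodge group $SO(\TT)$. Every Lagrangian fibration deforms to a very general one \cite{Mat2}. We assume that $\pi$ is very general. Then $NS(X)_\Q$ is spanned by $\eta$ and a relatively ample isotropic class $\theta$.

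The Lie algebra of the Hodge group of $H^*(X)$ is the simple algebra $\so(\TT)$. So it preserves the kernel of any morphism of Hodge structures defined on tensors of $H^*(X)$. We use this repeatedly. For example, every non-zero Hodge quotient of $H^3(X)$ has $h^{2,1}\ge2$.

Let $\Gamma\subset\Omega^1_B\cong\pi_*T_{X/B}$ be the kernel of the exponential map. A local section $\xi$ of $\Gamma$ generates a circle action. Hence it gives a contraction $i_\xi\colon R\pi_*\Q\to R\pi_*\Q[-1]$, which is a derivation of the cup product.

\begin{prop}\label{facts}
\begin{enumerate}
\item The class $\theta$ induces isomorphisms $\Omega^i_B\cong R^i\pi_*\OO_X$. The first of them restricts to $\Gamma_\Q\cong R^1\pi_*\Q$, $\xi\mapsto i_\xi\theta$.
\item The space $\TT$ restricts to zero on every fiber, and $H^3(X,\Q)$ restricts to zero on smooth fibers.
\item The local system $\mathbb V_\R$ is irreducible, and its period map is generically finite.
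\item The fiber over a general point of a component of $\Delta$ is reduced, of type I, II, III or IV. In type I the map $\pi$ has the local form $t=xy$, and the local monodromy of $\mathbb V$ is a transvection. In the other types the monodromy has finite order, and its eigenvalues other than $1$ are two simple eigenvalues $\zeta\ne\zeta^{-1}$.
\item Outside a subset of codimension three, $\Gamma_b$ spans a subspace of codimension at most two in $T_b^*B$.
\end{enumerate}
\end{prop}

\begin{proof}
For (1) see \cite{Mat1} and \cite[Prop.~4.4]{AR}. Part (2) follows from \cite[Prop.~4.5]{AR} and Voisin's appendix to \cite{SY1}. For (3) see \cite[Lemma 6.3]{KLM} and \cite{Bak}. For (4) see \cite[Cor.~1.2]{KOS} and the local models in \cite{HO,Kim2}; compare \cite[Lemma 2.2]{FWZ}. Finally, by \cite{dCKS} the groups $T^*_bB/\Gamma_b$ form a $\delta$-regular group scheme. So their abelian quotients have dimension at least $n-2$ outside codimension three, which gives (5).
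\end{proof}

\subsection{The operators $D_\alpha$}\label{operators}

We use Saito's theory \cite{Sai} and omit Tate twists. Perverse sheaves are shifted so that local systems of full support sit in degree $0$. Write $R\pi_*\Q=\bigoplus P_i[-i]$. Since $\pi$ is equidimensional, $P_0=\Q$ and
\[
M:=P_1=V\oplus R.
\]
Here $V=IC(\mathbb V)$, and $R$ is supported on $\Delta$. Generically $R=\mathcal R[-1]$, where $\mathcal R$ is the finite local system of type $(1,1)$ that records the extra components of the fibers. Counting dimensions in $H^2(X)$ gives $H^1(B,M)=H^1(B,V)=\TT$.

Relative hard Lefschetz for $\theta^{n-1}$ makes $M$ self-dual. We denote adjoints by a superscript $t$. The inclusion $\iota\colon M[-1]\to R\pi_*\Q$ satisfies $\iota^t\theta^{n-1}\iota=1$. A class $v\in\TT_\CC$ gives morphisms $v\colon\CC\to M[1]$ and $v^t\colon M\to\CC[1]$. For $\alpha\in H^3(X)$ we put
\[
D_\alpha=\iota^t\circ\theta^{n-2}\alpha\circ\iota\ \colon\ M\to M[1].
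\]
This element of $\Ext^1(M,M)$ is self-adjoint and has weight one.

The operator $R_{\theta,\eta}$ splits $H^3(X)$ into two eigenspaces. By \cite{SY1} they split the perverse filtration. One of them is $H^2(B,M)$. The other, which we call $S$, maps isomorphically onto $H^1(B,P_2)$ and is killed by $R_{\bs,\theta}$. Over $B\setminus\Delta$ the class $D_\alpha$ is, up to a constant, the image of $\alpha$ in $H^1(\wedge^2\mathbb V)\subset H^1(\End\mathbb V)$.

\begin{lemma}\label{nonzero}
If $0\ne\alpha\in S_\CC$, $v\in\TT$ and $q(v)\ne0$, then $D_\alpha v\ne0$ in $H^2(B,M)$.
\end{lemma}

\begin{proof}
By \eqref{vector}, $\int\kappa^{2n-3}\alpha\beta=q(\kappa)^{n-2}l_{\alpha,\beta}(\kappa)$ with $l_{\alpha,\beta}$ linear. By hard Lefschetz and equivariance, $l_{\alpha,\beta}(v)$ is a non-degenerate form in $\alpha,\beta\in H^3$. It pairs $S$ with $H^2(B,M)$. For $\beta\in H^2(B,M)$ it is a non-zero multiple of $\int(\theta\eta)^{n-2}\alpha v\beta$, which is the pairing of $D_\alpha v$ with $\eta^{n-2}\beta$.
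\end{proof}

Fix a five-dimensional subspace $\TT_0\subset\TT_\R$ containing $\operatorname{Re}\sigma$ and $\operatorname{Im}\sigma$. Let $S_0\subset S_\R$ be an irreducible $\so(\TT_0)$-submodule, to be specified in Proposition \ref{choice}. The spin representations of $\so(2,3)$ and $\so(3,4)$ are real. So $\dim S_0=4$, and $S_0$ generates an irreducible eight-dimensional module over $\so(\TT_0\oplus\langle\theta,\eta\rangle)$. Note that $\Sym^2S_0$ is irreducible.

\section{A quadratic relation on the third cohomology}\label{quadratic}

This section does not use the fibration. For $\xi,\xi'\in H^*(\Omega^1_X)$ put $(\xi,\xi')=\Lambda(\xi\xi')$. For $u,v\in H^{1,1}$ we have $(u,v)=q(u,v)\bs$, and we set
\[
u\curlywedge v=u\,(v,\cdot)-v\,(u,\cdot)\in H^2(\End\Omega^1_X).
\]
A class $\alpha\in H^{2,1}$ satisfies $\Lambda\alpha=0$. It defines $\hat\alpha\in H^1(\End\Omega^1_X)$ by $\hat\alpha\xi=\Lambda(\alpha\xi)$. Thus $\hat\alpha u=R_{\bs,u}\alpha$.

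To fix signs, we treat a $(p,r)$-form as a polynomial of degree $p$ in commuting variables $x$, with coefficients of parity $p+r$. Then $\sigma=-(x,x)/2$ and $\Lambda$ is half the Laplacian. Also $\alpha=(x,\hat\alpha x)/2$, with $\hat\alpha$ a symmetric matrix of odd entries. Traces are supertraces, so $\tr1=-2n$.

\begin{thrm}\label{relation}
Let $H_0\subset H^2(X,\R)$ be a seven-dimensional subspace containing $\operatorname{Re}\sigma$, $\operatorname{Im}\sigma$ and a K\"ahler class. Let $\mathbb S\subset H^3(X,\R)$ be an irreducible $\so(H_0)$-submodule. Suppose that $\alpha\in\mathbb S^{2,1}$, that $u,v\in H_0^{1,1}$ span an isotropic plane, and that $\hat\alpha u=\hat\alpha v=0$. Then
\[
\hat\alpha^2\in\CC\cdot u\curlywedge v.
\]
\end{thrm}

The proof compares two evaluations of one norm, in the spirit of the graph identities of Hitchin and Sawon \cite{HS}.

\begin{proof}
\step1 Take the hyperk\"ahler metric with K\"ahler class in $H_0$. Scale it so that $\Lambda$ is adjoint to $\sigma$, and normalize $L^2$-norms by $\|1\|=1$. The adjoint of multiplication by $a\in H^2$ is $\Lambda_{a^\dagger}$, where $a^\dagger=\bar a$ on the positive three-space and $a^\dagger=-\bar a$ on its complement. Hence a compact form $K$ of $Spin(H_0\otimes\CC)$ acts by unitary ring automorphisms.

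Put $f^\#=J\bar f$, where $J$ is the second complex structure. This antilinear operation preserves products, bidegrees, harmonic forms and $\mathbb S_\CC$. On $H^{1,1}$ it equals $a\mapsto-a^\dagger$.

For $f\in H^{p,r}$, contract all holomorphic indices and define $w(f)$ by
\[
f^\#(\partial_x)f=\epsilon_{p+r}\,w(f)\,\bs^r.
\]
The signs are chosen so that $w$ is positive on $\ker\Lambda_\sigma$. After possibly replacing $J$ by $-J$, they are $\epsilon_3=\epsilon_4=1$ and $\epsilon_2=\epsilon_6=-1$.

Let $r\le3$ and write $f=f_0+\bs f_1$ with $\Lambda_\sigma f_i=0$. Then $w(f)=w(f_0)-w(f_1)$. The pointwise Hodge--Riemann relations for $\bs$ give
\begin{equation}\label{norm}
\|f\|^2=n(n-1)\cdots(n-r+1)\,w(f)+\|\Lambda_\sigma f\|^2.
\end{equation}
If $r>n$, then $w(f)$ is undefined and the first term is zero.

\step2 We may assume that $q(u,u^\dagger)=q(v,v^\dagger)=1$, $q(u,v^\dagger)=0$ and $w(\alpha)=1$. Use the maximal torus of $K$ for which $\sigma,u,v$ have the three basic weights. The weights $\frac12(\pm1,\pm1,\pm1)$ of $\mathbb S$ have multiplicity one. The vectors
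\[
\alpha,\qquad\alpha'=\alpha^\#,\qquad\beta=\hat\alpha'u
\]
have weights of signs $(+++)$, $(+--)$, $(-+-)$, and all have square norm $n$. In particular $w(\beta)=1/(n-1)$. Put $m=\Lambda(\alpha'\beta)=\hat\alpha'^2u$.

Up to scalars of modulus one, the products $\alpha\alpha'$, $\alpha\beta$ and $\alpha'\beta$ are conjugate under the Weyl group. The element with $\sigma\mapsto\bs$, $u\mapsto v^\dagger$, $v\mapsto u$ takes $\Lambda_\sigma(\alpha\beta)$ to $m$. Thus
\begin{equation}\label{weyl}
\|\alpha\alpha'\|=\|\alpha\beta\|,\qquad\|\Lambda_\sigma(\alpha\beta)\|=\|m\|.
\end{equation}

By \eqref{vector}, there is a linear form $l$ with
\[
\Lambda_a\Lambda_b\Lambda_c(\alpha\alpha')=q(a,b)l(c)+q(b,c)l(a)+q(c,a)l(b).
\]
By weight, $l$ is proportional to $q(\sigma,\cdot)$. Since $\Lambda^2(\alpha\alpha')=\tr(\hat\alpha\hat\alpha')=-2\bs$, we get $l(\bs)=-n$. Applying this to $\alpha\alpha'$ and to its conjugate $\alpha'\beta$, we find
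\begin{equation}\label{lower}
\Lambda_\sigma(\alpha\alpha')=-\frac{\sigma^2}{n-1},\qquad\Lambda_\sigma m=\lambda v^\dagger\ \text{ with }|\lambda|=1.
\end{equation}
The square norms of these two classes are $2n/(n-1)$ and $n$.

\step3 Define $t$ by $\tr(\hat\alpha^2\hat\alpha'^2)=t\bs^2$. For odd quadratic polynomials the Leibniz rule reads
\[
(f_1f_2)(\partial_x)(g_1g_2)=-\langle f_1,g_1\rangle\langle f_2,g_2\rangle+\langle f_1,g_2\rangle\langle f_2,g_1\rangle-\tr(\hat f_1\hat g_1\hat f_2\hat g_2),
\]
where $\langle f,g\rangle=\tr(\hat f\hat g)/2$. Similarly,
\[
(\alpha'\beta^\#)(\partial_x)(\alpha\beta)=-\langle\alpha',\alpha\rangle(\beta^\#,\beta)-(\hat\alpha'\beta,\hat\alpha\beta^\#).
\]
We have $\alpha'^\#=-\alpha$ and $m^\#=-\hat\alpha\beta^\#$. Therefore
\[
w(\alpha\alpha')=1+t,\qquad w(\alpha\beta)=\frac1{n-1}-w(m).
\]
Apply \eqref{norm} to $\alpha\alpha'$, $\alpha\beta$ and $m$, and use \eqref{weyl} and \eqref{lower}:
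\begin{align*}
\|\alpha\alpha'\|^2&=n(n-1)(1+t)+\frac{2n}{n-1},\\
\|\alpha\beta\|^2&=n(n-2)-(\|m\|^2-n)+\|m\|^2=n(n-1).
\end{align*}
The two norms agree, so $t=-2/(n-1)^2$.

\step4 The classes $\hat\alpha'^2$ and $u^\dagger\curlywedge v^\dagger$ lie in $H^2(\Sym^2\Omega^1_X)$. The bundle $\Sym^2\Omega^1_X$ is hyperholomorphic and has no sections. So all of its $H^2$ is $\bs$-primitive, and the Hermitian form $-\tr(\gamma\gamma^\#)/\bs^2$ on it is positive definite \cite{Ver2}.

For this form $\hat\alpha'^2$ has square norm $-t=2/(n-1)^2$, and $u^\dagger\curlywedge v^\dagger$ has square norm $2$. Their product is $\pm2(v,m)/\bs^2$. By \eqref{lower}, $m$ is the sum of $\lambda\bs v^\dagger/(n-1)$ and a $\bs$-primitive class. So the product has modulus $2/(n-1)$. This is equality in the Cauchy--Schwarz inequality, and the two classes are proportional. Apply $\#$ to conclude.
\end{proof}

\section{The relation on the base}\label{base}

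Let $0\ne\alpha\in S_0^{2,1}$. Then $\hat\alpha\theta=0$. The space $S_0^{2,1}$ is the spin representation of $\so(\TT_0^{1,1})$, so $\hat\alpha v=0$ for some isotropic $v\ne0$ in $\TT_0^{1,1}$. Theorem \ref{relation} gives $\hat\alpha^2=c\,\theta\curlywedge v$.

\begin{thrm}\label{square}
On a general plane $\Pi\subset B$, the element $D_\alpha^2\in\Ext^2(M|_\Pi,M|_\Pi)$ is a linear combination of $v\sigma^t$, $\sigma v^t$ and $\sigma\sigma^t$.
\end{thrm}

The idea is to exchange the roles of $\sigma$ and $\theta$, as in the perverse--Hodge symmetry of Shen--Yin \cite{SY2} and Schnell \cite{Sch}. We need this exchange for a Massey product, so we first carry it out on forms.

\subsection{Exchanging $\sigma$ and $\theta$}

Represent $\alpha,\theta,v$ by harmonic forms. We work in the Dolbeault algebra of $X$ with coefficients in $\pi^*\wedge^\bullet T_B$, where $T_B$ counts as odd. Let $\tau=d\pi$, a section of $\Omega^1_X\otimes\pi^*T_B$. Put $e=(\theta,\tau)$ and $y=\hat\alpha\tau$. The forms $\tau$ and $e$ are even, and $y$ is odd.

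\begin{lemma}\label{forms}
The form $\theta^n\tau-n\theta^{n-1}\sigma e$ is $\db$-exact. There are forms $k_i$ with
\begin{gather*}
\db k_1=(n-1)\theta^{n-2}\alpha y+c\theta^{n-1}v\tau,\\
\db k_2=(n-1)\theta^{n-2}\alpha e+\theta^{n-1}y,\qquad\db k_3=\theta^{n-1}ve,
\end{gather*}
such that the closed form $ek_1-yk_2-c\tau k_3$ is the sum of an exact form and a multiple of $\tau$.
\end{lemma}

\begin{proof}
We have $H^1(X,\pi^*T_B)=H^0(\End T_B)$, and $v$ restricts to zero on a smooth fiber. So $(v,\tau)=\db f$ for some $f$. Write $\hat\alpha^2=c\,\theta\curlywedge v+\db\psi$ with $\psi$ skew. Put
\[
h_1=\sigma^{n-1}(\psi\tau+c\theta f),\qquad h_3=\sigma^nf/n,\qquad h_2=h_4=0.
\]
We use $(\tau,\psi\tau)=0$ and the pointwise identities
\[
(n-1)\sigma^{n-2}\alpha\xi=\sigma^{n-1}\hat\alpha\xi,\qquad n\sigma^{n-1}\xi\xi'=\sigma^n(\xi,\xi').
\]
They give
\begin{equation}\label{sys}
\begin{aligned}
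\db h_1&=(n-1)\sigma^{n-2}\alpha y+c\sigma^{n-1}ve,&\db h_3&=\sigma^{n-1}v\tau,\\
\db h_2&=(n-1)\sigma^{n-2}\alpha\tau-\sigma^{n-1}y,&\db h_4&=\tau h_1-yh_2-ceh_3.
\end{aligned}
\end{equation}

The contraction $E=[\Lambda,\theta]$ is a nilpotent derivation commuting with $\db$. It satisfies $E\sigma=-\theta$, $E\tau=e$ and $Ee=0$. The forms $E\theta$, $Ev$, $E\alpha$ and $Ey=(\hat\alpha\theta,\tau)$ are exact. Apply the automorphism $\exp(-zE)$ to \eqref{sys}, with $z$ a variable.

Solvability of \eqref{sys} depends only on the cohomology classes of $\sigma,\alpha,v,\tau,e,y$. This is the homotopy extension property for the free differential algebra on these generators and the $h_i$. So \eqref{sys} has a solution, polynomial in $z$, with $\sigma$ replaced by $\sigma+z\theta$ and $\tau$ by $\tau-ze$. Let $h_{i,j}$ be the coefficient of $z^j$ in this solution, and put
\[
k_1=h_{1,n-2}+ch_{3,n-1},\qquad k_2=-h_{2,n-1},\qquad k_3=-h_{3,n}.
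\]
These forms have the required differentials. The last equation gives
\[
\db h_{4,n-1}=\tau h_{1,n-1}-ek_1+yk_2,
\]
which is the remaining claim about the $k_i$. The first assertion follows in the same way from $\sigma^n\tau=0$, by taking the coefficient of $z^n$.
\end{proof}

\subsection{Proof of Theorem \ref{square}}

The associated graded of a filtered $\mathcal D_B$-module is a graded $\Sym T_B$-module. The de Rham functor identifies complexes of such modules with differential graded $\Omega^\bullet_B$-modules. It takes $\gr_F\pi_+\OO_X$ to the Dolbeault complex of $X$, on which cup products act by wedge products; see \cite{Sch}.

Write $N=\bigoplus N^p=\gr_FM$ and $N(k)^p=N^{p+k}$. Put
\[
G_p=[N^p\to\Omega^1_B\otimes N^{p-1}\to\cdots],
\]
starting in degree $0$. For a coherent sheaf $\mathcal F$, let $\mathcal F_p$ be $\mathcal F$ placed in degree $p$, with $T_B$ acting by zero. The Koszul resolution gives $\Hom(\mathcal F_p,N[k])=\Hom(\mathcal F,G_p[k])$.

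We have $G_p=0$ for $p<0$ and $G_0=R^1\pi_*\OO_X$. Dually, $N^p=0$ for $p>1$ and $N^1=T_B$. The class $e$ is a morphism $(\Omega^1_B)_0\to N$ that is an isomorphism on $G_0$. Its adjoint $e^t\colon N\to(T_B)_1$ is an isomorphism on $N^1$.

\step1 \emph{The class $y$ comes from the summand $M$.} Its component in $P_0$ lies in $H^1(\End T_B)=0$. Its components in $P_i$ with $i\ge3$ vanish for degree reasons.

Its component in $P_2$ is a section of $\gr_FP_2\otimes T_B$ killed by the action of $T_B$. This section vanishes generically, because $\alpha$ restricts to zero on smooth fibers. So it generates a submodule with support of dimension less than $n$. As $\gr_FP_2$ is Cohen--Macaulay of pure dimension $n$, the section is zero.

\step2 \emph{A Toda bracket vanishes.} Consider the following endomorphism of the associated graded of $M\oplus M\oplus\CC\oplus\CC$, together with a column and a row:
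\[
\Xi=\begin{pmatrix}0&D_\alpha&v&\sigma\\D_\alpha&1&0&0\\\sigma^t&0&1&0\\v^t&0&0&1\end{pmatrix},\qquad
x=\begin{pmatrix}e\\y\\\tau\\0\end{pmatrix},\qquad x'=(e^t,\ y^t,\ 0,\ \tau^t).
\]
We suppress shifts and constant factors. The entries of $\Xi$ are induced by the wedge products with $\theta^{n-2}\alpha$, $\theta^{n-1}v$, $\theta^{n-1}\sigma$, $\theta^{n-1}$ and $\theta^n$. The constants are chosen so that the four exact forms of Lemma \ref{forms} express the equations $\Xi x=0$ and $x'\Xi=0$.

Eliminating the three invertible diagonal entries turns $(x',\Xi,x)$ into $(e^t,\gamma,e)$, where
\[
\gamma=D_\alpha^2-c_1v\sigma^t-c_2\sigma v^t\colon N\to N(2)[2].
\]
Hence $\gamma e=0$, $e^t\gamma=0$, and
\[
\langle e^t,\gamma,e\rangle=\langle x',\Xi,x\rangle\subset H^0(B,\Omega^1_B\otimes T_B\otimes T_B).
\]

We compute an element of the second bracket in the Dolbeault complex. Null-homotopies of $\Xi x$ and $x'\Xi$ are $(k_1,k_2,*,k_3)$ and $(k_1,k_2,k_3,*)$. The starred entries are multiplied by zero. So the element is the fiber integral of $ek_1-yk_2-c\tau k_3$, viewed as a skew tensor in $T_B\otimes T_B$.

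This form has type $(n+1,n)$, and $\db$-exact forms of that type integrate to zero over smooth fibers. By Lemma \ref{forms}, the element is therefore a section of the subbundle
\[
\mathrm{id}\otimes T_B+T_B\otimes\mathrm{id}\cong T_B^{\oplus2}.
\]
Its two parts have the form $e^t\circ(\sigma\otimes\xi)$ and $(\xi'\otimes\sigma^t)\circ e$, for global vector fields $\xi,\xi'$. Both lie in the indeterminacy, so the bracket contains zero.

It follows that $\gamma$ factors through a morphism $N'\to N''(2)[2]$, where $N'$ is the cone of $e$ and $N''=\ker e^t$.

\step3 Restrict to $\Pi$, which is non-characteristic. On a surface, a graded module has a Koszul resolution whose generators in degree $p$ are $G_{p+2}\otimes K_\Pi^{-1}[2]$. For $N'$ the complexes $G_k$ with $k\le0$ are acyclic, so all generators have degree at least $-1$. But $N''(2)$ lives in degrees at most $-2$. Thus $\gamma|_\Pi$ vanishes on the associated graded.

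So the filtered morphism $\gamma|_\Pi$ lifts to one that raises $F$ by three. The same resolution shows that $\Hom(N,N(k)[2])=0$ on $\Pi$ for $k\ge4$. For $k=3$ this group is
\[
H^0(\Pi,K_\Pi\otimes T_B\otimes T_B)=\CC,
\]
and it is spanned by $\sigma\sigma^t$. Hence $\gamma|_\Pi$ is a multiple of $\sigma\sigma^t$ in the filtered derived category. Forgetting the filtration proves the theorem.\qed

\section{Third cohomology and vanishing cycles}\label{vanishing}

Fix a very general plane $\Pi\subset B$; if $n=2$, then $\Pi=B$. Let $\Delta^\circ$ be the curve $\Delta\cap\Pi$ with finitely many points removed.

\subsection{Local triviality}

\begin{lemma}\label{decomposable}
For every $b\in\Pi$, the image of $H^3(X)$ in $H^3(F_b)$ lies in $I=H^1(F_b)\cdot H^2(F_b)$.
\end{lemma}

\begin{proof}
It suffices to find $v\ne0$ in $\TT^{1,1}$ such that $\hat\alpha v$ restricts into $I$ for all $\alpha\in H^{2,1}$. Indeed, the image of $H^3(X)$ in $H^3(F_b)/I$ is then a sum of spin representations of $\so(\TT)$ killed by $R_{\bs,v}$. So it is zero.

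Let $X_U$ be the preimage of a small ball around $b$. Each $v\in\TT^{1,1}$ is $d$-exact on $X_U$. So its Dolbeault class there is $\partial\varepsilon$ for some $\varepsilon\in H^1(X_U,\OO)$, which we may choose linearly in $v$. We may change $\varepsilon$ by any class from $H^1(X_U,\CC)$.

By Proposition \ref{facts}, the values of such classes at $b$ span a subspace of codimension at most two in the fiber of $R^1\pi_*\OO_X$. Since $\dim\TT^{1,1}\ge3$, there is $v\ne0$ with $\varepsilon=\sum f_k\varepsilon_k$, where the $f_k$ are functions on the ball vanishing at $b$. Let $\xi_k$ be their Hamiltonian vector fields. Modulo the ideal of $b$,
\[
\hat\alpha v=\Lambda(\alpha\,\partial\varepsilon)\equiv\sum\pm\,\varepsilon_k\wedge i_{\xi_k}\alpha.
\]

Pull this back to an $\operatorname{Aut}^0(F_b)$-equivariant resolution $\widetilde F$ of the reduced fiber. The map $H^1(F_b,\OO)\to H^1(\widetilde F,\OO)$ factors through $\gr^0_FH^1(F_b,\CC)$. So $\varepsilon_k|_{\widetilde F}$ comes from $H^1(F_b,\CC)$.

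Contraction with $\xi_k$ on $H^*(\widetilde F)$ is a component of the action of $H_1(\operatorname{Aut}^0(F_b),\CC)$. So it preserves the image of $H^*(F_b)$. Thus $\hat\alpha v|_{\widetilde F}$ comes from $I$.

The kernel of $H^3(F_b)\to H^3(\widetilde F)$ has weights at most $2$, whereas $H^3(X)$ is pure of weight $3$. By strictness, $\hat\alpha v|_{F_b}\in I$.
\end{proof}

\begin{lemma}\label{germ}
For $\alpha\in H^3(X)$ and $b\in\Pi$, the germ of $D_\alpha$ at $b$ is a sum of morphisms that factor through shifted constant sheaves.
\end{lemma}

\begin{proof}
By Lemma \ref{decomposable} we may assume that locally $\alpha=a\nu$, with $a=i_\xi\theta$ and $\deg\nu=2$. Write $i_\xi\nu=i_{\xi'}\theta$. As operators,
\begin{equation}\label{commutator}
(n-1)\theta^{n-2}a\nu=[i_\xi,\theta^{n-1}\nu]-\tfrac1n[i_{\xi'},\theta^n].
\end{equation}
For reasons of perverse degree, $i_\xi\circ\iota$ factors through $P_0=\Q$. Dually, $\iota^t\circ i_\xi$ factors through $P_{2n}=\Q$. The same holds for $\xi'$.
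\end{proof}

The vanishing cycles of $M$ along $\Delta^\circ$ form a local system $\phi M$ on the punctured conormal bundle. An element of $\Ext^1(M|_\Pi,M|_\Pi)$ acts on it by a class in $H^1(\End\phi M)$. We call this class its \emph{symbol}.

\begin{prop}\label{injective}
Let $M'$ be $V$ or a real summand of $R$, and let $\alpha\in H^3(X,\CC)$. If the block $V\to M'[1]$ of $D_\alpha|_\Pi$ has zero symbol, then this block is zero.
\end{prop}

\begin{proof}
All sheaves are restricted to $\Pi$. Using the self-duality of $V$, form the triangle
\[
V\otimes M'\to R\mathcal{H}om(V,M')\to Q\to.
\]
The complex $Q$ is supported on $\Delta$. Over $\Delta^\circ$ it is the direct image of $\Hom(\phi V,\phi M')$ from the punctured conormal bundle; this is Sato's triangle \cite{KS}. So the symbol of a class is its image in $H^1(\Delta^\circ,Q)$.

We claim that $H^1(\Pi,V\otimes M')=0$. We use Deligne's join construction from the proof of the connectedness theorem \cite{FL}. Let $J\subset\PP^5$ be the complement of two disjoint planes. It is a $\CC^*$-bundle over $\Pi\times\Pi$, and the diagonal lifts to a plane in $J$. Let $\mathcal F$ be the pullback of $V\boxtimes M'$ to $J$.

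The complement of the diagonal plane in $\PP^5$ is covered by three affine sets. Apply Artin vanishing to the direct image of $\mathcal F$ in $\PP^5$. It shows that $H^k(J,\mathcal F)=H^k(\Pi,V\otimes M')$ for $k\le1$. The left side vanishes by the K\"unneth formula, because $H^0(V)=H^0(M')=0$. This proves the claim.

So $\Ext^1(V,M')$ injects into $H^1(\Pi,Q)$. By Lemma \ref{germ}, the image of our block has zero germs. Suppose that its symbol vanishes too. By Mayer--Vietoris it then comes from the groups $H^0(Q)$ of small punctured discs in $\Delta^\circ$.

These groups consist of maps $\phi V\to\phi M'$ commuting with the monodromy. By Proposition \ref{facts}(4) they have even weight. The blocks of the $D_\alpha$ form a Hodge structure of weight one. So our block is zero.
\end{proof}

\subsection{Reducible fibers}

Put $\mathbb A_b=\gr^W_1H^1(F_b,\R)$.

\begin{lemma}\label{hyperplane}
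Let $H\subset B$ be a hyperplane. Let $\varrho$ be a real local system of rank one with finite monodromy on a dense open set $H^\circ\subset H$. Assume that $\varrho$ is trivial or that $H\subset\Delta$. Then $H^0(H^\circ,\mathbb A\otimes\varrho)$ has $h^{0,1}\le1$.
\end{lemma}

\begin{proof}
Pass to a finite cover of $H$ that trivializes $\varrho$ and separates the components of the fibers. Resolve the pullback of $X$. By the theorem of the fixed part, a flat section of type $(0,1)$ comes from a class $a\in H^{0,1}$ of the resolution.

The fiber integral of $\sigma a\theta^{n-1}$ is a $\varrho$-valued $1$-form on $H^\circ$. It is holomorphic on a smooth projective model of the cover. Since $\sigma$ is non-degenerate, the resulting map $\mathbb A_b^{0,1}\to T_b^*H$ has a kernel of dimension at most one. It is injective if $H\subset\Delta$.

If $\varrho$ is trivial, all these forms vanish, so $h^{0,1}\le1$. If $H\subset\Delta$, two independent sections would give two forms with non-zero wedge product. This product would be a holomorphic $2$-form on $H$, which is impossible.
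\end{proof}

\begin{prop}\label{choice}
One can choose $S_0$ and a real summand $M_0\subset M$ such that $M_0|_\Pi$ is preserved by all $D_\alpha$, $\alpha\in S_0$, and one of the following holds.
\begin{itemize}
\item[(a)] $M_0=V$.
\item[(b)] $M_0=V\oplus\bigoplus R_i$. The $R_i$ have generic rank one on distinct components of $\Delta$, none of which is a hyperplane. The $D_\alpha$ are \emph{odd}, that is, they interchange $V$ and $\bigoplus R_i$. Their blocks $V\to R_i[1]$ are non-zero.
\end{itemize}
Moreover, let $D'\in\Ext^1(M_0|_\Pi,M_0|_\Pi)$ be self-adjoint of weight one, and odd in case (b). If the symbol of $D'$ vanishes on all components of $\Delta\cap\Pi$ other than lines, then $D'=0$.
\end{prop}

\begin{proof}
Write $P_2=IC(\wedge^2\mathbb V)\oplus P_2'$. Then $S=IH^1(B,\wedge^2\mathbb V)\oplus H^0(B,\mathcal H^1P_2')$.

\step1 Suppose that the first summand is non-zero, and choose $S_0$ inside it. Then $\alpha\in S_0$ restricts to zero on the fibers over general points of $\Delta$. A morphism $V\to R[1]$ is determined by its germs at these points. So (a) holds.

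The group $\Ext^1(V|_\Pi,V|_\Pi)$ injects into $H^1(\Pi\setminus\Delta,\End\mathbb V)$. The self-adjoint part of weight one of the latter is $IH^1(\Pi,\wedge^2\mathbb V)=IH^1(B,\wedge^2\mathbb V)$. So $D'$ is a block of some $D_\alpha$.

Along a line its symbol vanishes automatically. Indeed, the monodromy-invariant part of $\End\phi V$ is constant there, and the cohomology of a punctured line has even weights. Proposition \ref{injective} gives $D'=0$.

\step2 Now suppose that $IH^1(B,\wedge^2\mathbb V)=0$, and take any $S_0$. The block $V\to V[1]$ of $D_\alpha$ vanishes.

Fix a component of $\Delta$. There the block $V\to R[1]$ is a flat map $f_\alpha\colon\mathbb A\to\mathcal R$. The block $R\to R[1]$ is a class $\mu_\alpha\in H^1(\Delta^\circ,\End\mathcal R)$. Let $\varrho\subset\mathcal R_\R$ be the span of the images of the $f_\alpha$, $\alpha\in S_0$.

For a linear form $\lambda$ on $\mathcal R_b$, the kernel of $\alpha\mapsto\lambda f_\alpha$ is $\so(\TT)$-stable. Hence $f_\alpha$ is onto $\varrho_\CC$ for every non-zero $\alpha\in S_0\otimes\CC$.

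Let $\alpha\in S_0^{2,1}$. By Theorem \ref{square}, the block $V\to R[2]$ of $D_\alpha^2$ vanishes. So $\mu_\alpha f_\alpha\in H^1(\Delta^\circ,\Hom(\mathbb A,\mathcal R))$ dies when $\mathbb A$ is replaced by $R^1\pi_*\R$. It therefore comes from $H^0(\Hom(W_0R^1\pi_*\R,\mathcal R))$, which has type $(1,1)$. But it lies in $F^2$, so it is zero.

The surjection $f_\alpha$ splits by semisimplicity. Hence $\mu_\alpha|_\varrho=0$, and by conjugation this holds for all $\alpha\in S_0$. Let the $R_i$ be the summands defined by the non-zero $\varrho$. Then $M_0|_\Pi$ is preserved and the $D_\alpha$ are odd.

\step3 We show that $\varrho$ has rank at most one. In types II--IV the monodromy of $\phi V$ has no eigenvalue $1$. So the symbol of $f_\alpha$ vanishes, and $\varrho=0$ by Proposition \ref{injective}.

In type I, the vanishing cycles of $R\pi_*\Q$ are given by the cohomology of the singular locus of the fiber, as a module over $H^*(X)$. This locus is a disjoint union of abelian varieties. The space $\phi M$ is its $H^0$, and $\phi P_{2n-1}$ is its top cohomology. Both $\theta^{n-1}$ and $\theta^{n-2}\alpha$ act on each connected component separately. Hence, on a finite cover, the periods of the symbols of all $D_\alpha$ are commuting symmetric matrices.

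Here $\phi V$ is a line. On $\phi V\oplus\varrho$ the periods have the shape $\left(\begin{smallmatrix}0&w^t\\w&0\end{smallmatrix}\right)$ with $w\in\varrho$. Two such matrices commute only if their vectors $w$ are proportional. So the symbols take values in a subsystem of $\varrho$ of rank at most one. By Proposition \ref{injective}, so do the $f_\alpha$.

If $\varrho\ne0$, then $S_0$ embeds into $H^0(\mathbb A\otimes\varrho)$. By Lemma \ref{hyperplane} the component is not a hyperplane. Thus (b) holds.

\step4 An odd self-adjoint $D'$ of weight one is given by flat sections $a\otimes\nu$ of $\mathbb A\otimes\varrho$. By the Lefschetz theorem they extend from $\Delta^\circ$ to a dense open subset of $\Delta$. The products $a\nu\in H^3(F_b)$ form a section of $\mathcal H^1P_2'$, so they come from a class $\alpha\in H^3(X)$.

By \eqref{commutator}, $f_\alpha$ is a non-zero constant multiple of $a\otimes\nu$. So Proposition \ref{injective} applies to $D'$ again.
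\end{proof}

\begin{lemma}\label{lines}
For every line $\ell\subset\Pi$, the restriction $H^2(B,M_0)\to H^2(\ell,M_0)$ is zero.
\end{lemma}

\begin{proof}
No $R_i$ has $\ell$ in its support, so only $V$ matters. The group $H^2(\ell,V)$ consists of the coinvariants of $R^1\pi_*\Q$ on an open part of $\ell$. If the restriction is non-zero, then $\mathbb A|_\ell$ has a constant summand that is a Hodge quotient of $H^3(X)$.

Since $\Pi$ is very general, such lines form a family with a member in every general plane. By Bertini's theorem, they sweep out either $B$ or a hyperplane.

In the first case $\mathbb V$ has a factor with constant periods, contrary to Proposition \ref{facts}(3). In the second case $\ell$ is a general line of the hyperplane. So $\mathbb A$ has a constant summand with $h^{0,1}\ge2$ on the hyperplane, contrary to Lemma \ref{hyperplane}.
\end{proof}

\section{The abelian surface}\label{surface}

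\subsection{The Radon transform}

Let $\Rad$ be the Radon transform from $\Pi$ to the dual plane $\Pi^\vee$. Its stalk at $\ell$ is the cohomology on $\ell$. It commutes with duality and respects Hodge structures.

By \cite{Bry}, $\Rad$ is invertible up to constant sheaves. It sends a non-constant simple Hodge module to another one plus constant summands, and it preserves $\Ext^1$ between such modules. The vanishing cycles along a dual curve are those along the original curve, tensored with the sign character of a Morse point. So $\Rad$ preserves symbols on components other than lines.

The non-constant part of $\Rad V$ has full support. Otherwise $\mathbb V|_\Pi$ would come from a pencil of lines or would have a local monodromy eigenvalue $-1$. Proposition \ref{facts} excludes both. The $\Rad R_i$ have full support as well. Therefore
\[
\Rad M_0[1]=\TT_\R\oplus IC(L),\qquad H^1(\ell,M_0)=\TT_\R\oplus L_\ell\quad\text{for general }\ell.
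\]
Here $L=L_V\oplus\bigoplus L_i$ is a sum of distinct non-trivial irreducible local systems, corresponding to $V$ and the $R_i$.

The next two observations are due to Fu, Wang and Zheng \cite[Prop.~2.6, Lemma 2.7]{FWZ}. First, $H^1(\ell,M_0)$ has $h^{0,2}=h^1(\ell,\Omega^1_B)=1$. So $L$ is of type $(1,1)$, and its monodromy group $W$ is finite. Second, the projective bundle formula gives
\begin{equation}\label{IH}
IH^1(\Pi^\vee,L)=H^2(\Pi,M_0),\qquad IH^2(\Pi^\vee,L_V)=\TT,\qquad IH^2(\Pi^\vee,L_i)=0.
\end{equation}

Let $Z\to\Pi^\vee$ be a smooth projective equivariant model of the $W$-cover. Let $H$ be the pullback of the Fubini--Study form. Choose the sign of the polarization so that it is positive on $L$ and on $\TT^{1,1}$.

The operator $\Rad D_\alpha$ is a self-adjoint matrix on $\TT\oplus L$. Its entries are classes of weight one, so they lie in $H^1(Z)$. The $\TT\times\TT$ block is $W$-invariant and hence zero. Let $\varphi_\alpha$ be the $L\times L$ block, and let $\omega_{\alpha,u}\in H^1(Z)\otimes L$ be the image of $u\in\TT$.

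Under \eqref{IH}, the class $\omega_{\alpha,u}$ is $D_\alpha u$. By Lemma \ref{nonzero} it is not identically zero. By Lemma \ref{lines} it vanishes on every curve contracted by $Z\to\Pi^\vee$.

Restricted to $S_0\otimes\TT_0$, the map $\omega$ factors through Clifford multiplication, because the other irreducible summand has Hodge level three. We normalize this multiplication by $u\cdot u=(u,u)$. It is defined over $\R$, since the Clifford algebra with three positive and two negative squares is $M_4(\R)^{\oplus2}$. Write $\omega_{\alpha,u}=\omega_0(u\cdot\alpha)$ for $u\in\TT_0$.

Choose an orthonormal basis $u_1,\dots,u_k$ of $\TT_0^\perp\subset\TT_\R$, and put $\omega_j(\alpha)=\omega_{\alpha,u_j}$. On the Euclidean space $\mathbb E=L\oplus\R^{k+1}$ define
\[
\Phi_\alpha=\begin{pmatrix}\varphi_\alpha&\omega(\alpha)\\\omega(\alpha)^t&0\end{pmatrix},\qquad\omega=(\omega_0,\dots,\omega_k).
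\]
This is a $W$-equivariant symmetric matrix of harmonic $1$-forms on $Z$. It is real for $\alpha\in S_0$ and holomorphic for $\alpha\in S_0^{2,1}$. Brackets below are graded commutators.

\begin{lemma}\label{higgs}
For $\alpha\in S_0^{2,1}$ we have $\Phi_\alpha\wedge\Phi_\alpha=0$, and $[\Phi_\alpha,\overline\Phi_\alpha]$ is exact.
\end{lemma}

\begin{proof}
Let $v$ be as in Section \ref{base}. The plane $I=\langle\sigma,v\rangle$ is the Clifford annihilator of $\alpha$. A unit vector in $I^\perp\cap(\TT_0\otimes\CC)$ acts on $\alpha$ by $\pm1$. So $\Phi_\alpha$ is the operator induced by $\Rad D_\alpha$ on $I^\perp/I$, with the complement taken in $\TT_\CC\oplus L_\CC$.

By Theorem \ref{square}, $D_\alpha^2$ is a sum of terms $u'u^t$ with $u,u'\in I$. Their transforms factor through $\Rad\CC=\CC\oplus\CC[-2]$. In each of the two resulting composites, one factor is either the pairing with $u$ or the inclusion of $u'$. So they induce zero on $I^\perp/I$.

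Thus the holomorphic form $\Phi_\alpha\wedge\Phi_\alpha$ is exact on a Zariski open set, and it vanishes. The kernel of the bracket $\Sym^2S_0\to H^2(Z)\otimes\End\mathbb E$ is $\so(\TT_0)$-stable and non-zero. So it is everything.
\end{proof}

\subsection{Commutativity}

\begin{thrm}\label{diagonal}
There is a constant orthonormal basis of $\mathbb E$ in which all $\Phi_\alpha$ are diagonal.
\end{thrm}

The form $\Psi$ in the proof is suggested by Itoh's curvature formula for moduli of connections \cite{Itoh}. Informally, the symbol immerses our moduli space into a flat one.

\begin{proof}
\step1 Fix $\alpha\in S_0^{2,1}$ and put $\Phi=\Phi_\alpha$. By Lemma \ref{higgs}, $[\Phi,\overline\Phi]=\db\partial g$ for a smooth matrix-valued function $g$ of mean zero. It is $W$-equivariant and skew-symmetric, and its entries are purely imaginary. In case (b), $\Phi$ is odd if $\R^{k+1}$ is grouped with $L_V$, so $g$ is even.

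The $(2,0)$-form $[\Phi,\partial g]$ is $\db$-closed, since $[\Phi,[\Phi,\overline\Phi]]=0$. It is also $\partial$-exact, so it vanishes. Hence $[g,\Phi]$ is $\partial$-closed, and
\[
[g,\Phi]=\Psi+\partial f
\]
with $\Psi$ holomorphic, symmetric and equivariant. In case (b), $\Psi$ is odd.

We have $[\Phi,[g,\Phi]]=0$. So the holomorphic form $[\Phi,\Psi]$ is $\partial$-exact, and $[\Phi,\Psi]=0$. Finally,
\begin{equation}\label{bochner}
\int_Z\tr(\Psi\wedge\overline\Phi)\wedge H=\int_Z\tr(g\,\db\partial g)\wedge H.
\end{equation}
The right side vanishes only if $g$ is constant. We show that the left side vanishes.

\step2 \emph{The $L\times L$ block of $\Psi$ is zero.} This block acts on $IC(L)$ by cup product. So it is the Radon transform of some $D'$ as in Proposition \ref{choice}.

Let $C$ be the normalization of a ramification curve in $Z$. Along $C$, the function $g$ and the pullback of $\Phi$ commute with the inertia group. The symbol of $D'$ is the block of $\Psi|_C$ on the non-invariant part of $L$.

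In case (a) the non-trivial eigenvalues of inertia are simple. So $g$ and $\Phi$ are diagonal on this part, and they commute there.

In case (b) only the curves dual to the supports of the $R_i$ matter. There the non-invariant part is the sum of an even line and an odd line. On it the even skew matrix $g$ vanishes.

In both cases the block of $\Psi|_C$ is $\partial$-exact and holomorphic, hence zero. Proposition \ref{choice} gives $D'=0$.

\step3 The $\R^{k+1}\times\R^{k+1}$ block of $\Psi$ is $W$-invariant, hence zero. Let $\omega'_j$ be the columns of the remaining block, and write $\omega_j=\omega_j(\alpha)$. The $L\times L$ block of $[\Phi,\Psi]=0$ reads
\[
\sum_j(\omega_j\wedge\omega_j'^t+\omega'_j\wedge\omega_j^t)=0.
\]
Contract it with $\overline\omega_l\wedge\overline\omega_l^t$ and integrate:
\[
\sum_j\int_Z(\omega_j,\overline\omega_l)\wedge(\omega_j',\overline\omega_l)=0.
\]

The classes $(\omega_j,\overline\omega_l)$ and $(\omega'_j,\overline\omega_l)$ are $W$-invariant and vanish on all contracted curves. So they equal $G_{jl}H$ and $G'_{jl}H$ for some numbers $G_{jl}$ and $G'_{jl}$. Thus $\sum_jG_{jl}G'_{jl}=0$ for every $l$.

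The module $S_0$ has a unique invariant bilinear form up to scale, and the maps $\omega_j$ are real. So $G$ is a scalar multiple of a real symmetric matrix. After an orthogonal change of basis in $\R^{k+1}$, it is diagonal. Then $G_{ll}G'_{ll}=0$. If $G_{ll}=0$, then $\omega_l=0$. So $G'_{ll}=0$ for all $l$, and the left side of \eqref{bochner} vanishes.

\step4 We conclude that $[\Phi_\alpha,\overline\Phi_\alpha]=0$ pointwise. This identity is holomorphic in $\alpha$ and in the point in its first argument, and antiholomorphic in its second. By polarization, every value of every $\Phi_\alpha$, $\alpha\in S_0^{2,1}$, commutes with the adjoint of every other value.

So the values are normal matrices and commute with each other. Their real and imaginary parts are commuting real symmetric matrices, which can be diagonalized together.
\end{proof}

\subsection{The linear system}

\begin{thrm}\label{system}
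We have $b_2(X)=7$. There are an abelian surface $A$ of Picard rank one, a base point free ample line bundle $\LL$ on $A$, and an isomorphism $B\cong|\LL|$, $b\mapsto C_b$, such that
\[
\mathbb V_b\cong\ker\big(H_1(C_b,\Q)\to H_1(A,\Q)\big)
\]
as variations of Hodge structure on a dense open set.
\end{thrm}

\begin{proof}
\step1 The group $W$ permutes the joint eigenspaces of the $\Phi_\alpha$. Consider the smallest subspace of $\mathbb E$ that contains $\R^{k+1}$ and is stable under the $\Phi_\alpha$. It is $W$-stable. It contains $L_V$, because $\omega\ne0$ and, in case (b), $\Phi$ connects each $L_i$ with $L_V$.

Hence some vector of $\R^{k+1}$ has a component $x$ in a joint eigenspace such that $x$ projects non-trivially to $L_V$. The stabilizer $W'$ of this eigenspace fixes $x$. So the orbit of $x$ spans a permutation module
\[
L_V\subset\R[W/W']\subset\mathbb E.
\]
The eigenvalue of $x$ is non-zero, since otherwise $W'=W$. It is therefore an embedding of $S_0$ into $H^1(Z,\R)^{W'}$.

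Let $Y$ be a resolution of $Z/W'$. Then $q(Y)\ge2$. By \eqref{IH}, the space $H^2(Y,\Q)$ is spanned by $\TT$, by $H$, and by the curves contracted by $Y\to\Pi^\vee$. So $p_g(Y)=1$. Since $Y$ is not ruled, $\chi(\OO_Y)\ge0$. Thus $q(Y)=2$ and $\chi(\OO_Y)=0$.

By the classification of surfaces, $Y$ is birational either to an abelian surface or to a quotient of a product $C\times E$ with $E$ elliptic. The second case would give a non-zero Hodge morphism $\TT\otimes H^1(E)\to H^1(C)$. This is impossible, since the source is irreducible of level three. So $Y$ is birational to an abelian surface $A$. As $\TT\subset H^2(A,\Q)$, we get $\dim\TT=5$, and $A$ has Picard rank one.

The map $Y\to\Pi^\vee$ defines a net of curves $C_b\subset A$, $b\in\Pi$, in some linear system $|\LL|$. Apply the inverse Radon transform to the permutation module. For the normalization $\widetilde C_b$ of a general member, it gives
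\[
H^1(\widetilde C_b,\Q)\cong\mathbb V_b\oplus H^1(A,\Q).
\]
In particular $\widetilde C_b$ has genus $n+2$.

\step2 Now let $\Pi$ vary. Up to translation there are only countably many $(A,\LL)$ with $\TT\subset H^2(A,\Q)$. So one of them serves for an irreducible family of nets that dominates the space of planes.

For fixed $b$, the Torelli theorem leaves countably many possibilities for $C_b\in|\LL|$. So the graphs of these nets sweep out an irreducible variety that is generically finite over $B$. By Bertini's theorem its part over a general plane is irreducible. Hence it is birational to $B$.

We obtain a rational map $B\dashrightarrow|\LL|$ that is linear on general planes, and hence linear. It is injective by Proposition \ref{facts}(3). The isomorphism of variations extends from $\Pi$ to $B$ by the Lefschetz theorem.

\step3 We show that the linear system $B$ has no base points. Suppose that it has $r\ge1$ base points, possibly infinitely near, with multiplicities $m_i$. We may take $Y$ to be their blow-up. Then
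\[
H^2=2n+2-\sum m_i,\qquad\LL^2=H^2+\sum m_i^2.
\]

The divisor $H|_{\widetilde C_b}$ is special, is not canonical, and has $h^0\ge n$. The curve $\widetilde C_b$ is not hyperelliptic, because hyperelliptic curves in $A$ are rigid up to translation \cite{Pir}. Clifford's theorem gives $H^2\ge2n-1\ge3$, so $\sum m_i\le3$.

By Step 1, the curves of $H$-degree zero span a subspace of rank $r$ in $NS(Y)$. The last exceptional curve has positive degree. So one of them is the strict transform of a curve $C\subset A$. Let $\mu_i$ be the multiplicities of $C$, and put $\rho^2=\sum\mu_i^2$.

Since $A$ is simple, $C$ has geometric genus at least two. So
\[
C^2\ge2+\sum\mu_i(\mu_i-1)\ge2+\rho^2-\sqrt r\,\rho.
\]
Since the Picard rank is one,
\[
\LL^2\,C^2=(\LL\cdot C)^2=\Big(\sum m_i\mu_i\Big)^2\le(\LL^2-H^2)\rho^2.
\]
Together these give $H^2\rho^2-\sqrt r\,\LL^2\rho+2\LL^2\le0$. The discriminant must be non-negative, that is,
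\[
r\sum m_i^2\ge(8-r)H^2\ge15.
\]
But $\sum m_i\le3$ implies $r\sum m_i^2\le10$, a contradiction.

So there are no base points, and $\LL^2=2n+2$. Then $\dim|\LL|=n$ and $B=|\LL|$.
\end{proof}

\begin{rmk}\label{twotheta}
Suppose that $\LL=\OO(2\Theta)$ for a principal polarization $\Theta$, so that $n=3$. Then $A\to\Pi^\vee$ factors through the Kummer quartic. The anti-invariant part of the permutation module is a summand of $L$. It is the Radon transform of a rank one sheaf on the divisor of curves $\Theta_a\cup\Theta_{-a}$. So the fibers of $\pi$ over this divisor are reducible, and $\mathcal R$ contains the character that exchanges $\Theta_a$ and $\Theta_{-a}$.
\end{rmk}

\section{Shafarevich--Tate twists and the deformation type}\label{twists}

It remains to remove an isogeny and a torsor. Our treatment of the torsor follows the Brauer group method that Markman \cite{Mar1} used for K3 surfaces.

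Let $p\colon\mathcal C\to B$ be the universal curve of $|\LL|$. It is a $\PP^{n-1}$-bundle over $A$. Over $\CC(B)$, let $P^d$ be a fiber of the sum map $\Pic^d(\mathcal C/B)\to A$. The kernel $P=P^0$ is an abelian variety; these are the fibrations studied by Debarre \cite{Deb}.

The lattice of $P$ is $\Gamma_0=\ker(H_1(C_b,\Z)\to H_1(A,\Z))$. It is spanned by the vanishing cycles. By Theorem \ref{system}, $\Gamma_1=H_1(F_b,\Z)$ is a monodromy-invariant lattice in $\Gamma_0\otimes\Q$.

\subsection{The lattice}

\begin{lemma}\label{lattice}
After scaling, $\Gamma_0\subset\Gamma_1\subset\Gamma_0^\vee$. Outside codimension two, the corresponding isogeny extends to a finite \'etale map of N\'eron models $\mathcal P_0\to\mathcal P_1$. It has constant kernel $\mathsf K=\Gamma_1/\Gamma_0$ and is bijective on component groups.
\end{lemma}

\begin{proof}
Curves $C_1+C_2$ occur in $|\LL|$ in codimension $C_1\cdot C_2-1$. This number is at least three unless $\LL=\OO(2\Theta)$. In that case there are only finitely many non-reduced curves.

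Integral curves of geometric genus $g$ move in at most $g-2$ dimensions in $|\LL|$, with equality only if the general one is immersed \cite{DS}. So, apart from the divisor in Remark \ref{twotheta}, a general curve over each component of the discriminant is integral with one node.

Over a general plane, the singular points of the curves form the zero locus of two sections of the ample bundle $\omega_{\mathcal C/B}$ on a threefold. This locus is a connected curve. The Hessian is a section of an ample bundle on it, so each component contains a singularity that is not a node.

The vanishing cycles of an isolated curve singularity are conjugate up to sign, and their Dynkin diagram is connected by edges of weight $\pm1$ \cite{AGV}. Hence every vanishing cycle has intersection number $1$ with another one. If $\LL\ne\OO(2\Theta)$, it also follows that all vanishing cycles $\delta$ are conjugate up to sign.

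In that case scale $\Gamma_1$ so that $\langle\Gamma_1,\delta\rangle=\Z$. The Picard--Lefschetz formula gives $\delta\in\Gamma_1$. This proves both inclusions.

Now let $\LL=\OO(2\Theta)$. The discriminant consists of the dual Kummer quartic and sixteen planes. The local monodromies are $x\mapsto x+2\langle x,\delta\rangle\delta$ and $x\mapsto x+\langle x,\varepsilon\rangle\varepsilon$, respectively. Each plane meets the quartic in tacnodal curves, where $\langle\delta,\varepsilon\rangle=1$. Write
\[
\langle\Gamma_1,\delta\rangle=m\Z,\qquad\langle\Gamma_1,\varepsilon\rangle=m'\Z,\qquad\Gamma_1\cap\Q\delta=m''\Z\delta.
\]
Since $m'\varepsilon$ and $m''\delta$ lie in $\Gamma_1$, we get $m\mid m'\mid m''$. The fibers of $\pi$ over the quartic have $2m/m''$ components. By Remark \ref{twotheta} this number is at least two. So $m=m'=m''$, and we scale to make it $1$. Both inclusions follow.

In all cases the monodromy acts trivially on $\mathsf K$. Each vanishing cycle $\delta$ is primitive in $\Gamma_1$, and $\delta^\perp\cap\Gamma_1$ surjects onto $\mathsf K$. The statements on N\'eron models follow. The component groups are trivial, except for $\Z/2$ over the quartic.
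\end{proof}

\subsection{The twist}

\begin{thrm}\label{birational}
For some torsion $s\in\Sha^0$, the twist $X^s$ is birational over $B$ to the Albanese fiber $K_{\mathbf v}$ of a moduli space of sheaves on $A$. The Mukai vector $\mathbf v=(0,\LL,\chi)$ is primitive.
\end{thrm}

\begin{proof}
Choose an open set $B'\subset B$, with complement of codimension at least two, over which Lemma \ref{lattice} holds. By \cite{Kim1} we may assume that the smooth locus $X'$ of $\pi$ over $B'$ is a $\mathcal P_1$-torsor. The complement of $X'$ in $X$ has codimension at least two. So $X'$ is simply connected.

\step1 In this step cohomology has coefficients in $\Q/\Z$. Put $\mathcal C'=p^{-1}(B')$. Then $H^2(\mathcal C)=H^2(\mathcal C')$ and $H^3(\mathcal C)\subset H^3(\mathcal C')$.

The curves are reduced outside codimension three. Comparing residues along $B\setminus B'$, we see that a class in $H^3(B')$ vanishes if its pullback extends to $\mathcal C$. The Leray spectral sequence and the projective bundle formula now give two facts.
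\begin{itemize}
\item[(i)] Every class in $H^1(B',R^1p_*\Q/\Z)$ comes from $H^2(A)$.
\item[(ii)] Cup product with the hyperplane class embeds $H^1(A)$ into $H^2(B',R^1p_*\Q/\Z)$.
\end{itemize}

\step2 Let $x\in H^1(B',\mathcal P_1)$ be the class of $X'$. If $\LL=\OO(2\Theta)$, subtract from $x$ the image of the class of $P^1$. By Remark \ref{twotheta}, both torsors permute their two components by the same character. So in all cases $x$ comes from the identity component of $\mathcal P_1$.

Let $\mathcal T_i$ be the torsion subsheaf of the identity component of $\mathcal P_i$. Since $x$ is torsion, it lifts to $H^1(B',\mathcal T_1)$. There is an exact sequence
\[
0\to\mathsf K\to\mathcal T_0\to\mathcal T_1\to0.
\]
We have $\mathcal T_0\subset R^1p_*\Q/\Z$. Because $\Gamma_1\subset\Gamma_0^\vee$, this inclusion sends $\mathsf K$ into $H^1(A,\Q/\Z)$.

By (ii), the map $H^2(B',\mathsf K)\to H^2(B',\mathcal T_0)$ is injective. So $x$ lifts to $H^1(B',\mathcal T_0)$. Hence $X'$ is the quotient of a $\mathcal P_0$-torsor by $\mathsf K$. This is a connected \'etale cover of $X'$, so $\mathsf K=0$.

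\step3 By (i), the lifted class comes from an element $t+r\,c_1(\LL)$ of $H^2(A,\Q/\Z)$, with $r\in\Q$ and
\[
t\in c_1(\LL)^\perp=H^1(B,\Gamma_\Q).
\]
The class $-t$ defines a torsion element $s\in\Sha^0$. The twist $X^s$ is a projective hyperk\"ahler deformation of $X$ by \cite[Thm.~A]{AR} and \cite[Thm.~A]{Ab}.

The class $x-t$ has trivial image in the Brauer group of the generic curve. So its image in $H^1(\CC(B),\Pic^0)$ is the class of some $\Pic^d$. Every $\CC(B)$-point of $A$ is constant and lifts to $\Pic^0$. Hence $H^1(\CC(B),P)$ injects into $H^1(\CC(B),\Pic^0)$.

Therefore the smooth locus of $X^s$ over $B'$ is analytically isomorphic to the N\'eron model of some $P^d$. By Levi's extension theorem this isomorphism is birational. We may change $d$ by a multiple of $\LL^2$, so that $\chi=d-n-1\ne0$. Then $P^d$ is the generic fiber of $K_{\mathbf v}\to B$.

\step4 Suppose that $\mathbf v=m\mathbf w$ with $m\ge2$ and $\mathbf w$ primitive. By \cite{Rap}, which builds on \cite{KLS}, the variety $K_{\mathbf v}$ is birational to a hyperk\"ahler manifold only if $(m,\mathbf w^2)=(2,2)$. In that case the manifold is of O'Grady's six-dimensional type and has $b_2=8$ \cite{PR}. This contradicts $b_2(X)=7$.
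\end{proof}

\subsection{Proofs of the main theorems}\label{end}

Theorem \ref{B} is the combination of Theorems \ref{system} and \ref{birational}.

\begin{proof}[Proof of Theorem \ref{A}]
By the results quoted in the introduction, $X$ deforms to a manifold with a very general Lagrangian fibration over $\PP^n$. By Theorem \ref{birational}, a further deformation is birational to $K_{\mathbf v}$. Here $\mathbf v$ is primitive and $\mathbf v^2=2n+2\ge6$. The polarization is generic, because $A$ has Picard rank one.

By Yoshioka's theorem \cite{Yos}, $K_{\mathbf v}$ is a hyperk\"ahler manifold of Kummer type. Birational hyperk\"ahler manifolds are deformation equivalent \cite{Huy}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
Here we drop the standing assumption $b_3\ne0$. Theorem \ref{A} gives $b_3(X)=0$. By \cite[Subsection 6.3]{AR} there is an exact sequence
\[
H^0(B,R^2\pi_*\Q)\xrightarrow{d_2}(\Sha/\Sha^0)\otimes\Q\to H^3(X,\Q).
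\]
So $d_2$ is surjective. By \cite[Thm.~D]{Ab}, twists whose class lies in the image of $d_2$ preserve $b_2$.

If the fibers are reduced and irreducible, then $d_2=0$ by \cite[Subsection 6.3]{AR}. So the finitely generated group $\Sha/\Sha^0$ is finite. The last assertion is then \cite[Thm.~C]{AR}.
\end{proof}

\end{document}
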